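\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\osc}{osc}

\title{Generic non-uniqueness beyond the Yudovich class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $2<p<\infty$, almost every vorticity in $L^1\cap L^p(\R^2)$, in the sense of prevalence, is the initial value of uncountably many solutions of the unforced 2d Euler equation. In weak $L^p$ with $p$ large, the same holds on an open and dense set. The solutions are strong limits of smooth solutions, and they separate immediately. Both statements come from a local criterion. We exhibit an algebraic point singularity which forces non-uniqueness whatever the vorticity is elsewhere, and which still does so after any small perturbation with the same order of singularity.
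\end{abstract}

\section{Introduction}

A bounded vorticity determines the future of a planar ideal fluid. A basic question is how much of this determinism survives when the vorticity is unbounded. We study this question for the Euler equation on $\R^2$ without force,
\begin{equation}\label{eq:E1}
\partial_t\omega+u\cdot\nabla\omega=0,
\end{equation}
\begin{equation}\label{eq:E2}
u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad x^\perp=(-x_2,x_1).
\end{equation}
Two opposite behaviours are now known for vorticity in $L^p$. Elgindi, Murray and Said \cite{EMS} found a class of algebraic singularities on which the equation is locally wellposed. On the other hand, Coiculescu \cite{Co1,Co2}, Choi \cite{Choi} and Hou, Qin, Song and Zhang \cite{H1,H2} recently constructed data with more than one solution. In both cases the data are specially prepared. This leaves open whether non-uniqueness is an accident which a perturbation of the datum removes, or the normal state of affairs.

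We show that it is the normal state of affairs. Informally, our results are as follows.

\begin{theorem}
Let $2<p<\infty$, and consider solutions of \eqref{eq:E1}--\eqref{eq:E2} which are strong limits of smooth solutions.
\begin{itemize}
\item There is a point singularity of order $|x|^{-\alpha}$, with $\alpha>0$ as small as we like, such that every datum in $L^1\cap L^p$ which resembles it near one point has uncountably many solutions.
\item Almost every datum in $L^1\cap L^p$ has uncountably many solutions.
\item If $p$ is large, so does every datum in an open and dense subset of $L^1\cap L^{p,\infty}$.
\end{itemize}
\end{theorem}

Thus every set of data in $L^1\cap L^p$ for which such solutions are unique, even for a short time, is negligible. At $p=\infty$, by contrast, there is uniqueness for all data.

\subsection{Background and Related Work}

\subsubsection*{Existence and Uniqueness Results}
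Yudovich proved global existence and uniqueness for vorticity in $L^1\cap L^\infty$ \cite{Y63}, and later for vorticity whose $L^p$ norms grow slowly with $p$ \cite{Y95}. This allows singularities such as $\log\log(1/|x|)$, whose propagation is studied in \cite{DEL}; see also \cite{V99}. For vorticity in $L^1\cap L^p$, global solutions were obtained as limits of smooth ones by DiPerna and Majda \cite{DM}.

The class of \cite{EMS} consists of symmetric vorticities with an analytic-type singularity modelled on $(r+\theta)^{-\alpha}$. Its solutions can develop a stronger singularity in finite time. That paper derives from this an instability of the motion at the singular point, and asks whether the instability can reach the bulk of the fluid, with a view to non-uniqueness in $L^p$. This question is our starting point.

\subsubsection*{Non-uniqueness Results}
Vishik \cite{V18}, see also \cite{ABC}, proved non-uniqueness in $L^1\cap L^p$ in the presence of a force. Without force, Bru\`e, Colombo and Kumar \cite{BCK} used convex integration to reach vorticity in $L^p$ for some $p$ close to $1$. The unforced problem for large $p$ was settled in \cite{Co1,Co2,Choi,H1,H2}. Coiculescu's datum is a radial steady state, Choi's is a sequence of rotating quadrupoles, and \cite{H2} treats arrays of neutral vortices. The data of Coiculescu and of Choi belong to every $L^p$ with $p<\infty$.

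The idea that an instability can climb from infinitely small scales in finite time goes back to Lorenz \cite{Lo}, and we take it from these works. The closest to ours is \cite{Choi}. It also uses desingularized unstable configurations of point vortices, and it measures the effect of one scale on the next by an exponentially weighted integral of a multipole moment. There a topological argument adjusts the datum at every scale so that all the configurations stay near equilibrium. Here the datum is given to us and cannot be adjusted.

\subsubsection*{Generic Data}
Convex integration gives dense sets of data with non-unique solutions, for velocity in $L^2$ \cite{SW} and for vorticity in $L^p$ with $p$ near $1$ \cite{BCK}. In the other direction, Galeati \cite{Ga} proved wellposedness for a residual set of velocities in $L^2$. His proof rests on the density of smooth data and on weak-strong stability. One should therefore not expect non-uniqueness to be generic in the sense of Baire in a space where smooth functions are dense. In such spaces we use the measure-theoretic notion of prevalence \cite{Ch,HSY}. To our knowledge, no prevalent or open set of non-uniqueness data was known for solutions with vorticity in $L^p$, $p>2$.

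\subsection{Main Results}

For $2<p<\infty$ let $X_p=L^1\cap L^p(\R^2)$. We call $\omega$ a \emph{limit solution} in $X_p$ if there are smooth compactly supported solutions of \eqref{eq:E1}--\eqref{eq:E2} which converge to $\omega$ in $C([0,T];X_p)$ for every $T$. A limit solution is a global weak solution, its velocity is bounded and H\"older continuous, and $\omega(t)$ is equimeasurable with $\omega(0)$.

We say that $\omega_0$ \emph{branches} in $X_p$ if it is the initial value of a continuum of limit solutions, no two of which agree on any interval $[0,t]$ with $t>0$.

\subsubsection*{A Stable Source of Non-uniqueness}

\begin{theorem}\label{thm:local}
There is $\alpha_0\in(0,\frac14)$ with the following property. For every $0<\alpha<\alpha_0$ there is a compactly supported function $\Omega$, smooth away from the origin, with $0\le\Omega\le C_\alpha|x|^{-\alpha}$, and for every $2<p<2/\alpha$ there is $\epsilon>0$, such that $\omega_0\in X_p$ branches in $X_p$ whenever
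\begin{equation}\label{eq:crit}
\limsup_{r\to0}\ r^{\alpha-\frac2p}\,\big\|\omega_0-c\,\Omega(\cdot-x_0)\big\|_{L^p(B(x_0,r))}<c\,\epsilon
\end{equation}
for some $x_0\in\R^2$ and some $c>0$.
\end{theorem}

Condition \eqref{eq:crit} involves no symmetry, sign or regularity, and it only concerns the germ of $\omega_0$ at $x_0$. It is unchanged if we add any bounded function to $\omega_0$. It also allows errors bounded by a small multiple of $|x-x_0|^{-\alpha}$.

\subsubsection*{Generic Non-uniqueness}

A subset of a Banach space $X$ is \emph{prevalent} if it contains a Borel set $G$ for which there is a compactly supported probability measure $\mu$ on $X$ with $\mu(G-b)=1$ for every $b\in X$. In finite dimensions this means that the set has full Lebesgue measure. Prevalent sets are dense, and countable intersections of them are prevalent \cite{HSY}.

\begin{theorem}\label{thm:generic}
\begin{enumerate}
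\item[(a)] For every $2<p<\infty$, the data which branch in $X_p$ form a prevalent subset of $X_p$.
\item[(b)] The same is true in $L^1\cap H^s$ for $0<s<1$ and in $L^1\cap W^{1,r}$ for $1<r<2$. Here branching is in $X_p$, with $p$ the Sobolev exponent.
\item[(c)] For every $2/\alpha_0<p<\infty$, there is an open and dense subset of $L^1\cap L^{p,\infty}$ whose elements branch in $X_3$. Their solutions stay bounded in $L^1\cap L^{p,\infty}$.
\end{enumerate}
\end{theorem}

In particular, at almost every point of $X_p$, the solution map defined on smooth data has no continuous extension on any time interval. The proof also shows that, for almost every $\omega_0$, \emph{all} data in $\omega_0+L^1\cap L^\infty$ branch.

\begin{remark}
We do not treat $p\le2$, and we obtain (c) only for large $p$. Our singularity is not the one produced by the blow up in \cite{EMS}, and we do not decide whether those particular solutions have more than one continuation.
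\end{remark}

\subsection{Some remarks on the proof}

The profile $\Omega$ consists of concentric regular octagons of small positive vortices. The $k$-th ring has radius $q^k$ and turns at a rate of order $\rho^k$, where $\rho$ is large and $q$ is very small. A vortex octagon is unstable. When ring $k+1$ breaks up, it gives ring $k$ a small push, and ring $k$ breaks up in its turn.

For a perturbed datum there is no steady solution to compare with, so we describe all the solutions at once. We attach to ring $k$ a number $Z_k$ which determines when it breaks up, and we prove that
\[
Z_k=f(Z_{k+1})+o(1),\qquad f(Z)=F\,Z^{1/\rho}\cos(\phi-\varsigma\log Z).
\]
The cosine appears because the two rings rotate at different speeds, so that the sign of the push depends on its timing. The map $f$ has a horseshoe, which survives any small continuous error. By the intermediate value theorem, every itinerary is then realized by a solution.

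Three facts make the error small. First, each ring has to be followed only for a bounded number of its own turns, so one tolerance $\epsilon$ serves at all scales. Second, we need not follow the debris of the rings which have broken up: it has one sign, and so it stays confined. Third, the rest of the fluid is merely in $L^p$ and may itself evolve non-uniquely, but it cannot concentrate at the singular point quickly enough to interfere.

One point requires care. The useful push comes from the fourth moment of the inner rings and has size $q^6$, while their uncontrolled second and third moments have sizes $q^4$ and $q^5$. We are saved by the spectrum of the octagon. To leading order, the second moment only excites a stable mode, and the third only excites a mode which grows too slowly to matter.

\subsection{Organization of the Paper}
Section \ref{sec:transfer} derives the relation between $Z_k$ and $Z_{k+1}$, using two estimates on the velocity whose proofs are postponed. Section \ref{sec:nonuniq} deduces Theorems \ref{thm:local} and \ref{thm:generic}. The two estimates are proved in Section \ref{sec:BS}, and the spectrum of the octagon is computed in the appendix.

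\section{Transfer of Instability between Scales}\label{sec:transfer}

We identify $\R^2$ with $\C$, so that
\[
\overline{K*\omega}(z)=\frac1{2\pi i}\int\frac{\omega(y)}{z-y}\,dy .
\]
The parameters are chosen in the following order. First come absolute constants $\kappa\ge100$ (Section \ref{sec:reduced}) and $A\ge1$ (Lemma \ref{lem:quiet}). Then come $\rho\ge1000A$ (Section \ref{sec:prooflocal}), a sufficiently small $q>0$, and finally $\epsilon$ (Lemma \ref{lem:background}). Constants $C$ and $O(\cdot)$ without subscripts are absolute. In particular they do not depend on $A$ or $\rho$, once $q$ is small enough.

\subsection{The vortex octagon}

Consider eight point vortices of circulation $2\pi$ around a fixed vortex of circulation $2\pi\nu$, where $\nu\ge0$ is small:
\begin{equation}\label{eq:pv}
\dot{\bar z}_j=-i\sum_{l\ne j}\frac1{z_j-z_l}-\frac{i\nu}{z_j},\qquad j\in\mathbb Z/8\mathbb Z .
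\end{equation}
Put $e_j=e^{i\pi j/4}$ and $\varpi=\frac72+\nu$, and define $\zeta\in\C^8$ by
\begin{equation}\label{eq:zeta}
z_j=e^{i\varpi t}e_j(1+\zeta_j).
\end{equation}
For $0\le m\le4$ let $E_m\subset\C^8$ be the complex span of $(e_j^m)_j$ and $(e_j^{-m})_j$. These spaces are mutually orthogonal, invariant under conjugation, and span $\C^8$. Let $E_c=E_0\oplus E_1\oplus E_2$, and let $\Pi_4$ be the orthogonal projection onto $E_4$. The following facts are classical \cite{Ha}, and are checked in the appendix.

\begin{lemma}\label{lem:spectrum}
Equation \eqref{eq:pv} is an autonomous equation $\dot\zeta=\cL\zeta+\mathcal N(\zeta)$, with $\mathcal N(\zeta)=O(|\zeta|^2)$. The real-linear map $\cL$ preserves each $E_m$. On $E_4$ it has the real basis of eigenvectors $\vv,\bar\vv$, with eigenvalues $\lambda,-\lambda$, where
\[
\lambda=\sqrt{8(1-2\nu)},\qquad \vv_j=(-1)^j(1+i\lambda/8).
\]
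For $t\ge0$, the norm of $e^{t\cL}$ is $O(1+t)$ on $E_c$ and $O(e^{0.7\lambda t})$ on $E_3$. Finally, if $\bar g_j=-i(-1)^jM$ with $M\in\C$, then the coefficient of $\vv$ in $g$ is $\re(\beta M)$, where $\beta=4/\lambda-i/2$.
\end{lemma}

We write $\lambda_0=2\sqrt2$ and $\beta_0$ for the values at $\nu=0$.

\begin{lemma}\label{lem:orbit}
Let $\nu=0$. For each $Z\ge0$ there is exactly one solution $\zeta^Z$ such that
\begin{equation}\label{eq:asym}
\zeta^Z(s)=Ze^{\lambda_0s}\vv+O(e^{1.2\lambda_0s})\qquad\text{as }s\to-\infty .
\end{equation}
It is global, it satisfies $\zeta^Z_{j+2}=\zeta^Z_j$, and $\zeta^Z(s)=\zeta^1(s+\lambda_0^{-1}\log Z)$ for $Z>0$. There is $d_0\in(0,1)$ such that, along all these solutions, $|z_j|\le\sqrt2$ and the nine points $z_0,\dots,z_7,0$ have mutual distances at least $2d_0$.
\end{lemma}

\begin{proof}
Since $\|e^{t\cL}\|\le Ce^{\lambda_0t}$, a solution satisfying \eqref{eq:asym} solves
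\[
\zeta(s)=Ze^{\lambda_0s}\vv+\int_{-\infty}^se^{(s-s')\cL}\mathcal N(\zeta(s'))\,ds' .
\]
On a sufficiently negative half-line, the right side is a contraction among functions of the form \eqref{eq:asym}, for the supremum distance with weight $e^{-1.2\lambda_0s}$. This gives existence and uniqueness there. Uniqueness gives the translation formula and the invariance under $j\mapsto j+2$, which means $z_{j+2}=iz_j$.

The quantities $\sum|z_j|^2$ and $\prod_{j<l}|z_j-z_l|$ are conserved, so they equal their values on the regular octagon. The first gives $|z_j|\le\sqrt2$. The second then bounds all $|z_j-z_l|$ from below, and hence also $|z_j|=\frac12|z_j-z_{j+4}|$. In particular the solution is global.
\end{proof}

\subsection{The singular profile and its approximations}

Set
\[
\alpha=\frac{\log\rho}{\log(1/q)},\qquad \gamma=\rho q^2,\qquad \nu=\frac{8\gamma}{1-\gamma},\qquad \eta=q^\kappa .
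\]
From now on $\varpi,\lambda,\vv,\beta,\cL$ refer to this value of $\nu$. Note that $\nu\le q$. Define the time $\tau$ by
\begin{equation}\label{eq:tau}
q^6e^{\lambda\tau(1-1/\rho)}=1,\qquad\text{so that}\qquad q^{-6}\le e^{\lambda\tau}\le q^{-6.01},\qquad \tau\le3\log(1/q).
\end{equation}
Fix a radial function $0\le\varphi\in C_c^\infty(B(0,1))$ with integral $2\pi$. Our profile is
\begin{equation}\label{eq:Omega}
\Omega=\sum_{k\ge0}\Omega_k,\qquad \Omega_k(x)=\frac{\rho^k}{\eta^2}\sum_{j=0}^7\varphi\Big(\frac{q^{-k}x-e_j}{\eta}\Big).
\end{equation}
We call $\Omega_k$ the $k$-th \emph{ring}, and its eight summands the \emph{cores}. Each core has circulation $2\pi\gamma^k$. Since $\rho^k=(q^k)^{-\alpha}$, we have $\Omega\le C_q|x|^{-\alpha}$.

Let $2<p<2/\alpha$, and let $\omega_0$ satisfy \eqref{eq:crit}. By a translation and a rescaling of time we may take $x_0=0$ and $c=1$. Restrict $\omega_0-\Omega$ to $\{1/N\le|x|\le N\}$ and mollify it at a sufficiently small scale. This gives $b_0^N\in C_c^\infty$ with
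\begin{equation}\label{eq:bN}
b_0^N\to\omega_0-\Omega\ \text{ in }X_p,\qquad \|b_0^N\|_{L^p(B(0,r))}\le2\epsilon\, r^{\frac2p-\alpha}\quad\text{for }r\le r_0,
\end{equation}
where $r_0>0$ does not depend on $N$.

For a real parameter $|a|\le q^{5.5}$, we obtain $\Omega^{N,a}$ from $\Omega$ by two changes. We move the cores of ring $N$ to the points $q^Ne_j(1+a\vv_j)$. We replace all the rings $k>N$ by the single \emph{central blob} $\nu\gamma^Nq^{-2N-2}\varphi(q^{-N-1}x)$, which has the same total circulation. Then $0\le\Omega^{N,a}\le C_q|x|^{-\alpha}$, and $\Omega^{N,a}\to\Omega$ in $X_p$ uniformly in $a$.

Let $\omega^{N,a}$ be the global smooth solution with datum $\Omega^{N,a}+b_0^N$. Its velocity is bounded by a constant $U$ independent of $N$ and $a$, because its $X_p$ norm is conserved. We transport each core, the central blob and $b_0^N$ by the flow of $\omega^{N,a}$, and we keep their names. Let $b$ be the transport of $b_0^N$. For $k\le N+1$, let $\sigma_k\ge0$ be the sum of the central blob and the rings of index at least $k$, and let $c_k(t)$ be its center of mass.

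The \emph{variables of level $k$} are obtained by replacing each piece $g$ of the vorticity by
\[
\rho^{-k}g\big(\rho^{-k}t,\ c_k(\rho^{-k}t)+q^kz\big).
\]
This preserves the Euler equation, up to a spatially constant drift. In these variables, for $k\le N$, the cores of ring $k$ have circulation $2\pi$, and $\sigma_{k+1}$ has circulation $2\pi\nu$. Let $z_j(t)$ be the centers of mass of these cores, and let $w(t)$ be that of $\sigma_{k+1}$. Define $\zeta(t)$ by \eqref{eq:zeta}, and put
\[
M_n(t)=\frac1{2\pi}\int(z-w)^n\sigma_{k+1}(t,z)\,dz .
\]
We suppress the dependence of these quantities on $k,N,a$. Initially $w=0$ and $\zeta=a_k\vv$, where $a_N=a$ and $a_k=0$ for $k<N$.

The next lemma, proved in Section \ref{sec:background}, is the only place where the perturbation $b$ is estimated.

\begin{lemma}\label{lem:background}
If $\epsilon=\epsilon(q,p)$ is small enough, there are $k_1$ and $t_*>0$, independent of $N$ and $a$, with the following property. Let $k_1\le k\le N$. In the variables of level $k$, the oscillation of $K*b$ on the support of $\sigma_k$ is at most $\eta^2$ for
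\[
0\le t\le T_k:=\min(2\tau,\rho^kt_*).
\]
\end{lemma}

\subsection{Motion of one ring}

Put $\theta(t)=q^{3.95}e^{At}$. By \eqref{eq:tau} and $\rho\ge1000A$, we have $\theta\le q^{3.9}$ on $[0,2\tau/\rho]$. We say that level $k$ is \emph{quiet} if, for $0\le t\le\min(2\tau/\rho,\rho^kt_*)$, each core of ring $k$ lies within distance $q^{10}$ of its center and
\begin{equation}\label{eq:quiet}
|\zeta(t)|+|w(t)|\le\theta(t),\qquad |\Pi_4\zeta(t)|\le q^5 .
\end{equation}
We say that level $k$ is \emph{$H$-separated} on $[0,T]$ if the nine points $z_0,\dots,z_7,w$ stay in $\overline B(0,2)$ at mutual distances at least $d_0$, and $\int_0^T(|\zeta|+|w|)\,dt\le H$.

The following proposition reduces the PDE to a perturbation of \eqref{eq:pv}. It is proved in Section \ref{sec:reduced}.

\begin{proposition}\label{prop:reduced}
Let $k_1\le k\le N$. Suppose that all levels $k'<k$ are quiet, and that level $k$ is $H$-separated on $[0,T]$, where $T\le T_k$. If $q$ is small depending on $\rho$ and $H$, then the following hold on $[0,T]$.
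\begin{enumerate}
\item[(i)] The cores of ring $k$ lie within distance $q^{10}$ of their centers, and $\sigma_{k+1}$ lies within distance $q^{1/3}$ of $w$. If $\sigma_{k+1}$ lies within distance $3q$ of $w$ at a time $t_0$, as it does at $t_0=0$, then
\begin{equation}\label{eq:Mn}
|M_n(t)|\le C_{\rho,H}\,q^{n+2}(1+t-t_0),\qquad t\ge t_0,\quad n=2,3,4 .
\end{equation}
\item[(ii)] The centers satisfy
\begin{equation}\label{eq:rough}
\dot{\bar z}_j=-i\sum_{l\ne j}\frac1{z_j-z_l}+O(q),\qquad
\dot{\bar w}=-i\sum_l\frac1{w-z_l}+O\big(q|\zeta|+q|w|+\theta(t/\rho)\big).
\end{equation}
\item[(iii)] When $|\zeta|+|w|$ is less than a small absolute constant,
\begin{equation}\label{eq:fine}
\dot\zeta=\cL\zeta+g_c+g_3+g_4+O\big(q^{6.9}+|\zeta|^2+|w|^2\big),
\end{equation}
where $g_c\in E_c$, $g_3\in E_3$, and
\[
g_c=O\big(\theta(t/\rho)+q|w|\big),\qquad g_3=O(q^{4.9}),\qquad \bar g_{4,j}=-i(-1)^je^{-4i\varpi t}M_4 .
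\]
\end{enumerate}
\end{proposition}

The field of a regular octagon is very flat at its center:
\begin{equation}\label{eq:flat}
\sum_l\frac1{z-e^{i\varpi t}e_l}=\frac{8z^7}{z^8-e^{8i\varpi t}} .
\end{equation}
In the situation of (iii), equation \eqref{eq:rough} therefore gives
\begin{equation}\label{eq:w}
|\dot w|\le C\big(|\zeta|+|w|^2+q|w|+\theta(t/\rho)\big).
\end{equation}

\begin{lemma}\label{lem:quiet}
Let $A$ be a sufficiently large absolute constant. After decreasing $t_*$, all levels $0\le k\le N$ are quiet, for all $N\ge k_1$ and all $a$.
\end{lemma}

\begin{proof}
For $k<k_1$ we initially have $\zeta=w=0$, and the cores have radius $\eta<q^{10}$. All particles move with speed at most $U$. Hence these finitely many levels are quiet if $t_*$ is small.

For $k\ge k_1$ we use induction on $k$. Consider times $t\le\min(2\tau/\rho,\rho^kt_*)$. As long as $|\zeta|+|w|\le\theta(t)$, level $k$ is $1$-separated. Then \eqref{eq:Mn}, \eqref{eq:fine} and \eqref{eq:w} give $|\dot\zeta|+|\dot w|\le C_1\theta(t)$ with $C_1$ absolute. Choosing $A\ge2C_1$, we get
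\[
|\zeta|+|w|\le Cq^{5.5}+\tfrac12\theta(t)<\theta(t),
\]
so the bound persists. Projecting \eqref{eq:fine} gives $\Pi_4\dot\zeta=\cL\Pi_4\zeta+O(q^{5.9})$, and thus $|\Pi_4\zeta|\le Cq^{5.5}e^{2\lambda\tau/\rho}\le q^5$. The cores are confined by Proposition \ref{prop:reduced}(i).
\end{proof}

Fix $k_2\ge k_1$ with $\rho^{k_2}t_*\ge2\tau$. For $k_2\le k\le N$ define
\begin{equation}\label{eq:Z}
Z_k=e^{\lambda\tau}\Big(a_k+\re\int_0^{2\tau/\rho}\beta\, e^{-(\lambda+4i\varpi)t}M_4(t)\,dt\Big).
\end{equation}
We now show that $Z_k$ determines how ring $k$ breaks up. Below, $o(1)$ denotes a quantity which tends to zero as $q\to0$ with $\rho$ fixed, uniformly in $p,\omega_0,N,a$ and $k$.

\begin{lemma}\label{lem:follow}
There is an absolute constant $S_0$ with the following property. Fix $S>0$, let $q$ be small, and suppose that $k_2\le k\le N$ and $0\le Z_k\le1$. Then level $k$ is $H$-separated on $[0,\tau+S]$, with $H$ depending only on $S$, and
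\[
|\zeta(\tau+s)|\le e^{0.6\lambda s}\quad\text{for }-\tau\le s\le-S_0,\qquad
\sup_{|s|\le S}|\zeta(\tau+s)-\zeta^{Z_k}(s)|=o(1).
\]
\end{lemma}

\begin{proof}
\emph{The linear stage.} Put $h(t)=e^{0.6\lambda(t-\tau)}$. By \eqref{eq:tau}, on $[0,\tau]$ we have
\begin{equation}\label{eq:h}
1\le q^{-3.61}h,\qquad e^{0.7\lambda t}\le q^{-4.21}h,\qquad e^{\lambda t}\le q^{-6.01}h .
\end{equation}
Suppose that $|\zeta|\le h$ and $|w|\le C_2h$ on $[0,T]$, where $T\le\tau-S_0$. Both bounds hold strictly at time $0$. If $S_0$ is large in terms of $C_2$, then level $k$ is $1$-separated on $[0,T]$, and \eqref{eq:w} gives $|\dot w|\le Ch$ with $C$ independent of $C_2$. We fix $C_2$ so that this implies $|w|\le\frac12C_2h$.

Next apply Duhamel's formula to \eqref{eq:fine}, using Lemma \ref{lem:spectrum} and \eqref{eq:h}.
\begin{itemize}
\item The term $g_c$ is $O(q^{0.2}h)$, and so is its contribution to $\zeta$.
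\item The term $g_3$ contributes $O(q^{4.9}e^{0.7\lambda t})=O(q^{0.6}h)$.
\item The error $O(q^{6.9})$ contributes $O(q^{6.9}e^{\lambda t})=O(q^{0.8}h)$.
\item The quadratic terms contribute $O(h^2)$, because $h^2$ grows at the rate $1.2\lambda>\lambda$.
\item The component of $g_4$ along $\bar\vv$ contributes $O(q^{5.9})=O(q^2h)$.
\end{itemize}
The initial value and the component of $g_4$ along $\vv$ together contribute
\[
e^{\lambda t}\Big(a_k+\re\int_0^t\beta\, e^{-(\lambda+4i\varpi)t'}M_4(t')\,dt'\Big)\vv .
\]
We compare this with $Z_ke^{\lambda(t-\tau)}\vv$ by means of \eqref{eq:Mn}, which holds on $[0,T]$ and also, by Lemma \ref{lem:quiet}, on $[0,2\tau/\rho]$. For $t\le2\tau/\rho$ the difference is $O(q^{5.9})$. For larger $t$ it is at most
\[
C_\rho\tau q^6e^{\lambda(t-2\tau/\rho)}=C_\rho\tau e^{-\lambda\tau/\rho}e^{\lambda(t-\tau)}=o(1)\,h .
\]
We conclude that
\begin{equation}\label{eq:linear}
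\big|\zeta(t)-Z_ke^{\lambda(t-\tau)}\vv\big|\le o(1)\,h+Ch^2 .
\end{equation}
Since $e^{\lambda(t-\tau)}=h^{5/3}$, this gives $|\zeta|\le h/2$ for $S_0$ large and $q$ small. By continuity, all these bounds hold on $[0,\tau-S_0]$.

\emph{The nonlinear stage.} It suffices to consider a sequence of solutions with $q\to0$ and $Z_k\to Z$. Put $\xi=e^{-i\varpi t}w$. By \eqref{eq:rough} and the Arzel\`a--Ascoli theorem, a subsequence of $(\zeta,\xi)(\tau+s)$ converges locally uniformly on $(-\infty,-S_0]$. The limit of $\zeta$ solves the equation of Lemma \ref{lem:spectrum} with $\nu=0$. By \eqref{eq:linear} it satisfies \eqref{eq:asym}, so it equals $\zeta^Z$. The limit of $\xi$ is $O(e^{0.6\lambda_0s})$ and solves
\[
\dot{\bar\xi}=\tfrac72i\bar\xi-i\sum_l\frac1{\xi-e_l(1+\zeta_l^Z)} .
\]
By the fourfold symmetry of $\zeta^Z$, the sum is $O(|\xi|^3)$. Hence $\frac{d}{ds}|\xi|\le Ce^{1.2\lambda_0s}|\xi|$, and Gr\"onwall's lemma from $-\infty$ gives $\xi=0$.

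On $[-S_0,S]$, as long as the nine points stay in $\overline B(0,2)$ at mutual distances at least $d_0$, level $k$ is $H$-separated with $H=C(1+S)$. So \eqref{eq:rough} remains an $o(1)$ perturbation of the limiting ODE. Its solution $(\zeta^Z,0)$ satisfies these geometric conditions with room to spare, by Lemma \ref{lem:orbit}. Continuous dependence for ODEs now gives separation and convergence up to $s=S$.
\end{proof}

\subsection{The map from one scale to the next}

Let $Q(\zeta)=\sum_j(-1)^j(1+\zeta_j)^4$, so that $\sum_jz_j^4=e^{4i\varpi t}Q(\zeta)$ and $Q(0)=0$. Define
\begin{equation}\label{eq:F}
\mathcal F(Z)=\beta_0\int_\R e^{-(\lambda_0+14i)s/\rho}\,e^{14is}\,Q(\zeta^Z(s))\,ds .
\end{equation}

\begin{proposition}\label{prop:map}
If $k_2\le k<N$ and $0\le Z_{k+1}\le1$, then
\[
Z_k=\re\big(e^{i\phi_q}\mathcal F(Z_{k+1})\big)+o(1),\qquad\text{where }\phi_q=4\varpi\tau(1-1/\rho).
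\]
\end{proposition}

\begin{proof}
In the variables of level $k+1$, put
\[
\widetilde Q(s)=\frac{e^{-4i\varpi(\tau+s)}}{2\pi}\int z^4\sigma_{k+1}(\tau+s,z)\,dz .
\]
Passing from level $k+1$ to level $k$ multiplies circulations by $\gamma$ and lengths by $q$. So the fourth moment at level $k$ is $M_4(t)=\rho q^6e^{4i\varpi\rho t}\widetilde Q(\rho t-\tau)$. Substituting $\rho t=\tau+s$ in \eqref{eq:Z} and using \eqref{eq:tau}, we obtain
\begin{equation}\label{eq:Zint}
Z_k=\re\Big(\beta e^{i\phi_q}\int_{-\tau}^\tau e^{-(\lambda+4i\varpi)s/\rho}\,e^{4i\varpi s}\,\widetilde Q(s)\,ds\Big).
\end{equation}

Fix $S\ge S_0$. Lemma \ref{lem:follow} and Proposition \ref{prop:reduced}(i), applied at level $k+1$, give
\[
\widetilde Q(s)=Q(\zeta(\tau+s))+O(q),\qquad -\tau\le s\le S,
\]
where $\zeta$ refers to ring $k+1$. The term $O(q)$ contributes at most $C_\rho qe^{\lambda\tau/\rho}=o(1)$ to \eqref{eq:Zint}. The main term is $O(e^{0.6\lambda s})$ for $s\le-S$, and it equals $Q(\zeta^{Z_{k+1}}(s))+o(1)$ for $|s|\le S$.

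For $s\ge S$ we no longer follow ring $k+1$. However, at $s=0$ the whole of $\sigma_{k+1}$ lies in $B(0,3)$. So \eqref{eq:Mn} applies at the quiet level $k$, with $H=1$ and $t_0=\tau/\rho$. It gives $|\widetilde Q(s)|\le C_\rho(1+s)$ for $0\le s\le\tau$. Thus the part $|s|\ge S$ of \eqref{eq:Zint} is at most $o(1)$ plus a quantity which tends to zero as $S\to\infty$, uniformly in $q$. The same holds for the tails of \eqref{eq:F}. Since $(\lambda,4\varpi,\beta)\to(\lambda_0,14,\beta_0)$, we conclude by letting $q\to0$ and then $S\to\infty$.
\end{proof}

\section{Non-uniqueness and some consequences}\label{sec:nonuniq}

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:prooflocal}

\emph{Choice of $\rho$.} The function $e^{14is}Q(\zeta^1(s))$ is bounded. By \eqref{eq:asym},
\[
Q(\zeta^1(s))=32(1+i\lambda_0/8)e^{\lambda_0s}+O(e^{1.2\lambda_0s})\qquad\text{as }s\to-\infty,
\]
so it is not identically zero. Its two-sided Laplace transform is therefore holomorphic and not identically zero in the strip of real parts between $0$ and $\lambda_0$. Now $\mathcal F(1)/\beta_0$ is the value of this transform at $(\lambda_0+14i)/\rho$. It vanishes for only finitely many $\rho\in[1000A,2000A]$. We fix $\rho$ in this range with $F:=|\mathcal F(1)|>0$.

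\emph{The horseshoe.} The translation formula of Lemma \ref{lem:orbit} gives, for $Z>0$,
\[
\mathcal F(Z)=Z^{1/\rho-i\varsigma}\mathcal F(1),\qquad \varsigma=14(1-1/\rho)/\lambda_0>0 .
\]
Hence the map in Proposition \ref{prop:map} is $f(Z)=FZ^{1/\rho}\cos(\phi-\varsigma\log Z)$, where only the phase $\phi$ depends on $q$. As $\rho>1$, we can fix $Z_*\in(0,1)$ so small that
\[
FZ^{1/\rho}\ge2Z_*\qquad\text{for all }Z\in J:=[e^{-4\pi/\varsigma}Z_*,\,Z_*].
\]
On $J$ the argument of the cosine ranges over an interval of length $4\pi$, which contains four consecutive multiples of $\pi$. So there are disjoint closed intervals $J_0,J_1\subset J$ such that, on each of them, $f\ge2Z_*$ at one endpoint and $f\le-2Z_*$ at the other.

Choose $q_0$ so that, for $q<q_0$, all our smallness conditions hold, $\alpha<1/5$, and the error in Proposition \ref{prop:map} is at most $Z_*$. As $q$ ranges over $(0,q_0)$, the exponent $\alpha$ ranges over an interval $(0,\alpha_0)$.

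\emph{Realizing an itinerary.} Let $(i_k)_{k\ge k_2}$ be any sequence of zeros and ones, and let $N\ge k_2$. We claim that there is a parameter $a$ for which
\begin{equation}\label{eq:itinerary}
Z_k(a)\in J_{i_k}\qquad\text{for all }k_2\le k\le N .
\end{equation}
Each $Z_k$ is continuous in $a$, by continuous dependence for smooth solutions. The integral in \eqref{eq:Z} is $O(q^{5.9})$, so $Z_N(q^{5.5})\ge1$ and $Z_N(-q^{5.5})\le-1$. Thus the range of $Z_N$ contains $J$.

Suppose that $P$ is a closed interval of parameters with $Z_k(P)\supset J$. By continuity there is a closed subinterval $P'$ with $Z_k(P')=J_{i_k}$. If $k>k_2$, apply Proposition \ref{prop:map} at two parameters in $P'$ which are sent to the endpoints of $J_{i_k}$. It shows that $Z_{k-1}(P')\supset[-Z_*,Z_*]\supset J$. Descending from $k=N$ to $k=k_2$ gives nested intervals, and any point of the last one satisfies \eqref{eq:itinerary}.

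\emph{Passage to the limit.} We use the following part of the DiPerna--Lions theory \cite[Section II]{DL}, for $p>2$. If $u$ is divergence free and bounded, with $\nabla u\in L^\infty_tL^p_x$, then the linear transport equation has exactly one solution in $L^\infty_tX_p$ for each datum in $X_p$. If smooth divergence-free fields with uniform such bounds converge locally uniformly to $u$, and the data converge in $X_p$, then the solutions converge in $C([0,T];X_p)$ for every $T$.

Let $\omega^N$ be the solution selected in \eqref{eq:itinerary}. Its velocity $u^N$ is bounded in $L^\infty_tC_x^{1-2/p}$. Both $\nabla u^N$ and $\partial_tu^N=-K*\operatorname{div}(u^N\omega^N)$ are bounded in $L^\infty_tL^p_x$. So a subsequence of $u^N$ converges locally uniformly to a field $u$. Since $\omega^N(0)\to\omega_0$ in $X_p$, the vorticities converge to a limit solution $\omega$ with datum $\omega_0$, and $u=K*\omega$.

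Likewise, each $\sigma_k$ converges to the unique solution of the transport equation with velocity $u$ and datum $\sum_{n\ge k}\Omega_n$. The supports are uniformly bounded on bounded time intervals, so the centers and moments converge too. Hence the numbers $Z_k$ converge to numbers $Z_k[\omega]\in J_{i_k}$. By \eqref{eq:Z} and uniqueness for the transport equation, $Z_k[\omega]$ depends only on the restriction of $\omega$ to the interval $[0,2\tau\rho^{-k-1}]$ of physical time.

If the solutions built from two itineraries agree on some interval $[0,t]$ with $t>0$, the itineraries must therefore agree for all large $k$. Each itinerary is eventually equal to only countably many others. Choosing one itinerary from each class gives a continuum of solutions as required. \qed

\subsection{Proof of Theorem \ref{thm:generic}}

The key observation is that an $L^p$ function is harmless at almost every point. If $b\in L^p$ and $x_0$ is a Lebesgue point of $|b|^p$, then $\|b\|_{L^p(B(x_0,r))}=O_{b,x_0}(r^{2/p})$, and so
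\begin{equation}\label{eq:Leb}
\lim_{r\to0}r^{\alpha-\frac2p}\|b\|_{L^p(B(x_0,r))}=0 .
\end{equation}

\emph{Parts (a) and (b).} Let $X$ be one of the spaces in the statement. It embeds in $X_p$, where $2/p=1-s$ or $2/p=2/r-1$ in case (b). Fix $\alpha<\min(\alpha_0,2/p)$. By scaling, $\|\Omega_k\|_X\le C_{q,X}\,q^{k(2/p-\alpha)}$, so $\Omega\in X$.

Let $G_n$ be the set of $\omega_0\in X$ for which there is $x_0\in\overline B(0,1)$ with
\[
\|\omega_0-\Omega(\cdot-x_0)\|_{L^p(B(x_0,R))}\le\tfrac12\epsilon R^{\frac2p-\alpha}\qquad\text{for all }0<R\le1/n .
\]
It is closed, by compactness of $\overline B(0,1)$ and continuity of translations in $L^p$. So $G=\bigcup_nG_n$ is a Borel set. By Theorem \ref{thm:local}, every element of $G+L^1\cap L^\infty$ branches.

Let $\mu$ be the image of normalized Lebesgue measure on $\overline B(0,1)$ under the continuous map $x_0\mapsto\Omega(\cdot-x_0)\in X$. It has compact support. For every $b\in X$, \eqref{eq:Leb} shows that $b+\Omega(\cdot-x_0)\in G$ for almost every $x_0\in\overline B(0,1)$. That is, $\mu(G-b)=1$.

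\emph{Part (c).} Take $\alpha=2/p$, and let $\epsilon$ be given by Theorem \ref{thm:local} for the exponent $3$. Then $\Omega\in Y:=L^1\cap L^{p,\infty}\subset X_3$. On every ball of radius $r$,
\[
\|g\|_{L^3(B(x_0,r))}\le C_p\, r^{\frac23-\alpha}\|g\|_Y .
\]
Given $b\in Y$, choose a Lebesgue point $x_0$ of $|b|^3$. For every $c>0$, all the data
\[
b+c\,\Omega(\cdot-x_0)+g,\qquad \|g\|_Y<c\,\epsilon/C_p,
\]
satisfy \eqref{eq:crit} with the exponent $3$. They form an open ball whose center tends to $b$ as $c\to0$. The union of these balls is open and dense. The solutions stay bounded in $Y$ by equimeasurability. \qed

\section{Estimates from the Biot--Savart law}\label{sec:BS}

\subsection{The surrounding fluid}\label{sec:background}

\begin{proof}[Proof of Lemma \ref{lem:background}]
We work in physical variables and assume $\epsilon\le1$. In this proof, constants may depend on $q$ and $p$, but not on $\epsilon$ or $\omega_0$. H\"older's inequality on $B(x,2r)$ and on the dyadic annuli around it gives
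\begin{equation}\label{eq:osc}
\osc_{\overline B(x,r)}K*g\le Cr\sum_{j\ge1}(2^jr)^{-\frac2p}\|g\|_{L^p(B(x,2^jr))}.
\end{equation}
Put $D(g,r)=\sum_{j\ge1}(2^jr)^{-2/p}\|g\|_{L^p(B(0,2^{j+1}r))}$. For our initial data, the terms with $2^{j+1}r>r_0$ have a sum which is bounded independently of $r,N,a$. The other terms are controlled by \eqref{eq:bN} and by $\Omega^{N,a}\le C|x|^{-\alpha}$. So there is $r_1>0$, depending on $\omega_0$ and $\epsilon$ but not on $N$ or $a$, such that
\begin{equation}\label{eq:D}
D(b_0^N,r)\le C\epsilon r^{-\alpha},\qquad D(\omega^{N,a}(0),r)\le Cr^{-\alpha}\qquad\text{for }r\le r_1 .
\end{equation}

Let $\Phi_t$ be the flow of $\omega^{N,a}$, and put $Y(t)=\Phi_t(0)$ and $t_*=r_1/(8U)$. We claim that, for a small $c=c(q,p)>0$,
\begin{equation}\label{eq:away}
|\Phi_t(x)-Y(t)|\ge\tfrac12|x|\qquad\text{whenever }0\le t\le\min(t_*,c|x|^\alpha).
\end{equation}
Suppose that this holds up to a time $t_1\le t_*$. Let $r\le r_1$ and $t\le\min(t_1,cr^\alpha)$. Then every particle in $B(Y(t),2^jr)$ started in $B(0,2^{j+1}r)$. Since the flow preserves area, \eqref{eq:osc} and \eqref{eq:D} give
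\begin{equation}\label{eq:osc2}
\osc_{\overline B(Y(t),r)}u\le Cr^{1-\alpha},\qquad \osc_{\overline B(Y(t),r)}K*b\le C\epsilon r^{1-\alpha}.
\end{equation}
Choose $c$ so that $Cc\le1/4$. If $|x|=r\le r_1$, the first bound shows that $|\Phi_t(x)-Y(t)|\ge\frac34|x|$ at these times. If $|x|>r_1$, the same follows from $2Ut_*\le|x|/4$. As $u$ is Lipschitz, \eqref{eq:away} then extends beyond $t_1$, uniformly in $x$. This proves \eqref{eq:away}, and also \eqref{eq:osc2} for $r\le r_1$ and $t\le\min(t_*,cr^\alpha)$.

Now take $r=C'q^k$, where $C'=\max(4,(2\tau/c)^{1/\alpha})$, and choose $k_1$ so that $r\le r_1$ for $k\ge k_1$. Then $cr^\alpha\ge2\tau\rho^{-k}$. The support of $\sigma_k$ starts in $B(0,r/2)$. By \eqref{eq:osc2}, it stays in $B(Y(t),r)$ for $t\le\rho^{-k}T_k$, and the oscillation of $K*b$ on it is at most $C''\epsilon q^{k(1-\alpha)}$. The unit of velocity at level $k$ is $(\rho q)^k=q^{k(1-\alpha)}$. It remains to choose $\epsilon\le\eta^2/C''$.
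\end{proof}

\subsection{Confinement of positive vorticity}

We follow the arguments of Marchioro and Pulvirenti \cite{MP} and of Iftimie, Sideris and Gamblin \cite{ISG}, allowing a small non-Lipschitz part in the external field.

\begin{lemma}\label{lem:confine}
Let $\sigma\ge0$ be smooth and compactly supported, with mass $m>0$ and center of mass $c(t)$. Suppose that on $[0,T]$ it is transported by $K*\sigma+W$, where $W$ is smooth and divergence free, and
\[
|W(t,x)-W(t,x')|\le L(t)|x-x'|+\delta\qquad\text{on the support of }\sigma(t).
\]
Suppose that $\sigma(0)$ is supported in $\overline B(c(0),r)$ and that $\delta T\le r$. Put
\[
\mathcal E(t)=\exp\Big(2\int_0^tL\Big),\qquad R_n(t)=\Big(\frac1m\int|x-c(t)|^n\sigma(t,x)\,dx\Big)^{1/n}.
\]
Then, for every $n\ge1$,
\begin{equation}\label{eq:moments}
R_n(t)\le C_n\mathcal E(t)\big(r+(mr^2t)^{1/4}\big).
\end{equation}
If $R_n\le R$ on $[0,T]$ and $d\ge\max(r,R)$, then $\sigma(t)$ is supported within distance
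\begin{equation}\label{eq:support}
\mathcal E(T)\Big(2d+C_nT\big[mRd^{-2}+m^{1/3}\|\sigma\|_{L^4}^{2/3}(R/d)^{n/3}\big]\Big)
\end{equation}
of $c(t)$.
\end{lemma}

\begin{proof}
Write $y=x-c(t)$ and $d\mu=\sigma\,dx/m$. Since $K$ is odd, $\dot c=\int W\,d\mu$. Hence $|W-\dot c|\le L(|y|+R_1)+\delta$ on the support. Symmetrizing the self-interaction, we find for $n\ge2$ that
\[
\frac1n\frac{d}{dt}R_n^n\le2LR_n^n+\delta R_n^{n-1}
-\frac{m}{4\pi}\iint y\cdot y'^\perp\,\frac{|y|^{n-2}-|y'|^{n-2}}{|y-y'|^2}\,d\mu\,d\mu' .
\]
For $n=2$ the integral vanishes, so $R_2\le2r\mathcal E$.

Let $n\ge5$. As $\int y\,d\mu=0$, we may replace the integrand by
\[
y\cdot y'^\perp\Big(\frac{|y|^{n-2}-|y'|^{n-2}}{|y-y'|^2}-|y|^{n-4}+|y'|^{n-4}\Big).
\]
This is symmetric in $y$ and $y'$. For $|y'|\le|y|$ it is bounded by $C_n|y|^{n-4}|y'|^2$. Indeed, if $|y'|\le|y|/2$, the bracket is at most $C_n|y|^{n-5}|y'|$ in absolute value. Otherwise we use $|y\cdot y'^\perp|\le|y||y-y'|$ and the mean value theorem. We obtain
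\[
\dot R_n\le2LR_n+\delta+C_nmR_2^2R_n^{-3},\qquad\text{and so}\qquad
\frac{d}{dt}\frac{R_n}{\mathcal E}\le\delta+C_nmr^2\Big(\frac{R_n}{\mathcal E}\Big)^{-3}.
\]
This gives \eqref{eq:moments} for $n\ge5$. For smaller $n$ we use $R_n\le R_5$.

Now consider a particle of the support with $|y|\ge d$. The vorticity in $|y'|\le|y|/2$ gives it a radial velocity at most $CmR_1/d^2$, since there $|y\cdot K(y-y')|\le C|y'|/|y|$. The remaining vorticity has mass at most $m(2R/d)^n$. We bound its velocity by the inequality $\|K*g\|_{L^\infty}\le C\|g\|_{L^1}^{1/3}\|g\|_{L^4}^{2/3}$. Thus $\frac{d}{dt}|y|$ is at most $2L|y|+\delta$ plus $C_n$ times the square bracket in \eqref{eq:support}. Gr\"onwall's lemma completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reduced}}\label{sec:reduced}

We work in the variables of level $k$, and abbreviate $\theta=\theta(t/\rho)$. Thus $q^{3.95}\le\theta\le q^{3.9}$.

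\medskip\noindent\emph{Step 1: the outer rings.} Let $V$ be the complex conjugate of the velocity generated by the rings of index less than $k$. We claim that, for $|z|\le4$,
\begin{equation}\label{eq:V}
V(z)=V_0+V_1z+V_2z^2+V_7z^7+O(q^{6.9}),\quad V_1=O(\theta),\quad V_2=O(q^{4.9}),\quad V_7=O(q^6).
\end{equation}
Let $P_n$ be the conjugate velocity of ring $k-n$ in its own variables. The time of that level is $t/\rho^n$, so \eqref{eq:quiet} applies to it. We have
\[
V(z)=\sum_{n=1}^k(\rho q)^{-n}P_n(y_n+q^nz),\qquad y_n=\frac{c_k-c_{k-n}}{q^{k-n}} .
\]
Summing the bounds on $w$ at the levels $k-n,\dots,k-1$ gives $|y_n|\le2\theta$.

On $B(0,3/4)$ the function $P_n$ is holomorphic. It differs by $O(q^{10})$ from the field of eight point vortices at the centers of the cores, and by $O(\theta)$ from the field of the regular octagon. By \eqref{eq:flat} and Cauchy's estimates,
\[
P_n^{(m)}(y)=O(\theta)\qquad\text{for }m\le6,\ |y|\le2\theta .
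\]
The third derivative is smaller. With $z_j,\zeta$ referring to ring $k-n$,
\[
|P_n'''(0)|\le6\Big|\sum_jz_j^{-4}\Big|+Cq^{10}\le C\big(|\Pi_4\zeta|+|\zeta|^2+q^{10}\big)\le Cq^5,
\]
and therefore $P_n'''(y_n)=O(q^5+\theta^2)=O(q^5)$. The coefficient of $z^m$ in $V$ is
\[
V_m=\frac1{m!}\sum_{n=1}^k\rho^{-n}q^{n(m-1)}P_n^{(m)}(y_n).
\]
This gives the stated bounds on $V_1,V_2,V_7$, and $V_m=O(q^{6.9})$ for $3\le m\le6$. The Taylor remainder of order eight is $O(q^7)$. This proves \eqref{eq:V}. In particular, $V$ has Lipschitz constant $O(\theta)$ on $B(0,3)$.

\medskip\noindent\emph{Step 2: the supports.} Suppose that, on some initial interval, the cores lie within distance $d_0/4$ of their centers and $\sigma_{k+1}$ lies within distance $q^{1/3}$ of $w$. We improve both bounds, which proves that they hold on $[0,T]$. By Lemma \ref{lem:background}, we can use Lemma \ref{lem:confine} with $\delta=\eta^2$.

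For a core we take $m=2\pi$ and $r=\eta$. By separation and Step 1, we can take for $L$ an absolute constant $L_0$, independent of $\kappa$. Fix $\kappa\ge\max(100,1200L_0)$. Then \eqref{eq:tau} gives $\mathcal E\le\eta^{-0.01}$, and \eqref{eq:moments} gives $R_{18}\le\eta^{0.48}$. The $L^4$ norm of a core is $C\eta^{-3/2}$. With $n=18$ and $d=\eta^{1/8}$, the radius \eqref{eq:support} is at most $3\eta^{0.115}\le q^{10}$.

Consequently, on $B(w,d_0/4)$, the conjugate velocity of ring $k$ differs from
\[
P(z)=-i\sum_l\frac1{z-z_l}
\]
by a holomorphic function of size $O(q^{10})$. On separated configurations the derivatives of $P$ are bounded on this disc. Those of order at most six vanish at $z=w$ when $\zeta=w=0$, by \eqref{eq:flat}. Hence
\begin{equation}\label{eq:P}
P^{(m)}(w)=O(|\zeta|+|w|),\qquad m\le6 .
\end{equation}
For $\sigma_{k+1}$ we may therefore take $L=C(|\zeta|+|w|+q^{1/3})$, so that $\mathcal E\le C_H$. Its mass is $2\pi\nu\le C_\rho q^2$. Applying \eqref{eq:moments} from the time $t_0$, with $r=3q$, gives
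\begin{equation}\label{eq:Rn}
R_n(t)\le C_{n,\rho,H}\,q\,(1+t-t_0)^{1/4}.
\end{equation}
Since $|M_n|\le\nu R_n^n$, this proves \eqref{eq:Mn}. Also
\[
\|\sigma_{k+1}\|_{L^4}\le C\eta^{-3/2}\sum_{l\ge1}(\rho q^{1/2})^l\le\eta^{-3/2}.
\]
Take $n\ge15\kappa$, $R=q^{0.9}$ and $d=q^{1/2}$, so that $(R/d)^{n/3}\le\eta^2$. The radius \eqref{eq:support} is then at most $C_Hq^{1/2}<q^{1/3}$. This proves (i).

\medskip\noindent\emph{Step 3: the centers.} The self-interaction of a piece of vorticity does not move its center of mass. In particular, the frame of level $k$ moves with the average over $\sigma_k$ of $\overline V+K*b$. By Step 1 and Lemma \ref{lem:background}, on the support of $\sigma_k$ the conjugate of this field minus its average equals
\[
\widetilde V(z)+O(q^{6.9}),\qquad \widetilde V(z)=\widetilde V_0+V_1z+V_2z^2+V_7z^7,\qquad \widetilde V_0=O(\theta).
\]
We expand the field of $\sigma_{k+1}$ in multipoles about $w$. Here $M_0=\nu$ and $M_1=0$. By \eqref{eq:Rn}, the remainder after $M_4$ is $O(\nu R_5^5)=O(q^{6.9})$ on the cores. Replacing each core by its center costs $O(q^{10})$. Therefore
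\begin{equation}\label{eq:zj}
\dot{\bar z}_j=-i\sum_{l\ne j}\frac1{z_j-z_l}-\frac{i\nu}{z_j-w}-i\sum_{n=2}^4\frac{M_n}{(z_j-w)^{n+1}}+\widetilde V(z_j)+O(q^{6.9}).
\end{equation}
Similarly, averaging the Taylor expansion of $P$ over $\sigma_{k+1}$ gives
\[
\dot{\bar w}=P(w)+\frac{M_2}{2\nu}P''(w)+\frac{M_3}{6\nu}P'''(w)+O(R_4^4+\theta).
\]
For small $q$, \eqref{eq:Rn} gives $|M_2|+|M_3|\le\nu q$ and $R_4^4\le\theta$. Together with \eqref{eq:P}, these two equations prove (ii).

\medskip\noindent\emph{Step 4: the modes.} Let $|\zeta|+|w|$ be small, and put $\hat z_j=e^{i\varpi t}e_j$. For small $q$, \eqref{eq:Mn} gives $|M_n|\le q^{n+1.95}$ for $n=2,3,4$. The right side of \eqref{eq:zj} is therefore that of \eqref{eq:pv} plus
\[
-\frac{i\nu w}{\hat z_j^2}-i\sum_{n=2}^4\frac{M_n}{\hat z_j^{n+1}}+\widetilde V(\hat z_j)+O\big(q^{6.9}+|\zeta|^2+|w|^2\big).
\]
Here we used $q^{3.9}(|\zeta|+|w|)\le q^{7.8}+|\zeta|^2+|w|^2$. To pass to the equation for $\dot{\bar\zeta}_j$ we multiply by $\hat z_j$. This gives \eqref{eq:fine}, with
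\begin{align*}
\bar g_{c,j}&=V_7\hat z_j^8+\widetilde V_0\hat z_j-i\nu w\hat z_j^{-1}+V_1\hat z_j^2-iM_2\hat z_j^{-2},\\
\bar g_{3,j}&=V_2\hat z_j^3-iM_3\hat z_j^{-3},\qquad\qquad \bar g_{4,j}=-iM_4\hat z_j^{-4}.
\end{align*}
These vectors lie in $E_c$, $E_3$ and $E_4$ respectively, and they satisfy the stated bounds. \qed

\appendix

\section{Spectrum of the octagon}

\begin{proof}[Proof of Lemma \ref{lem:spectrum}]
Inserting \eqref{eq:zeta} into \eqref{eq:pv} gives
\[
\dot{\bar\zeta}_j=i\varpi(1+\bar\zeta_j)-i\sum_{l=1}^7\frac1{1+\zeta_j-e_l(1+\zeta_{j+l})}-\frac{i\nu}{1+\zeta_j}.
\]
We have $\sum_{l=1}^7(1-e_l)^{-1}=\frac72$ and $e_l(1-e_l)^{-2}=-(4\sin^2(\pi l/8))^{-1}$. So the right side vanishes at $\zeta=0$, and its linear part is
\[
i\varpi(\zeta+\bar\zeta)-i\mathcal D\zeta,\qquad\text{where}\quad (\mathcal D\zeta)_j=\sum_{l=1}^7\frac{\zeta_j-\zeta_{j+l}}{4\sin^2(\pi l/8)} .
\]
On $E_m$ the real matrix $\mathcal D$ is multiplication by
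\[
\frac12\sum_{l=1}^7\frac{\sin^2(\pi ml/8)}{\sin^2(\pi l/8)}=\frac12\sum_{l=1}^7\Big|\sum_{n=0}^{m-1}e_l^n\Big|^2=\frac{m(8-m)}2 .
\]
For $m=0,\dots,4$ these numbers are $0,\frac72,6,\frac{15}2,8$. With $\zeta=x+iy$, the linearized equation reads
\[
\dot x=\mathcal Dy,\qquad \dot y=(\mathcal D-7-2\nu)x .
\]
It is nilpotent on $E_0$, and has nonzero imaginary eigenvalues on $E_1$ and $E_2$. On $E_3$ the eigenvalues are $\pm\frac12\sqrt{15(1-4\nu)}$, and on $E_4$ they are $\pm\lambda$, with eigenvectors $\vv$ and $\bar\vv$. At $\nu=0$ the ratio of the two growth rates is $\sqrt{15/32}<0.69$. Finally, the coefficient of $\vv$ in $\big((-1)^j(x+iy)\big)_j$ is $\frac12(x+8y/\lambda)$. When $x-iy=-iM$, this equals $\re(\beta M)$.
\end{proof}

\end{document}
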